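\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\wn}[1]{\lVert#1\rVert_{\mathcal M}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Walsh projections of weak-type $(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Cohen's idempotent theorem, a translation invariant projection on the Cantor group is bounded on $L^1$ exactly when it is a signed sum of finitely many conditional expectations. The class of those which only satisfy
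$$T:L^1\longrightarrow L^{1,\infty}$$
is much larger, since it contains the martingale projections associated with any chain of subgroups. We prove that martingales account for all of it: an integer-valued Walsh multiplier is of weak-type $(1,1)$ if and only if it is a finite sum of martingale transforms. The number of terms and their size are bounded in terms of the weak-type norm alone. As applications, we obtain vector-valued extensions and a testing criterion.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a vector space over $\F$, let $G$ be its compact dual group, with its Haar probability measure, and let $w_x$ be the character of $G$ given by $x\in\Gamma$. If $\Gamma$ has a basis $e_1,e_2,\dots$, then $G$ is the Cantor group and $(w_x)_x$ is the Walsh system. A function $m$ on $\Gamma$ acts on Walsh polynomials by
$$T_m\Big(\sum_xc_xw_x\Big)=\sum_xm(x)c_xw_x,$$
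and we write $\wn m=\|T_m\|_{L^1\to L^{1,\infty}}$. For which sets $\Lambda\subseteq\Gamma$ is $\wn{\chi_\Lambda}$ finite?

Boundedness on $L^p$ for every $1<p<\infty$ is not enough. It holds for $\Lambda=\{e_1,e_2,\dots\}$, but
$$T_{\chi_\Lambda}\Big(\prod_{j\le N}(1+w_{e_j})\Big)=w_{e_1}+\dots+w_{e_N},$$
where the product has $L^1$ norm $1$ and the sum has $L^{1,\infty}$ quasi-norm of order $\sqrt N$.

Positive examples come from martingales. If $V$ is a subspace, $T_{\chi_V}$ is the conditional expectation with respect to the $\sigma$-algebra generated by $\{w_x:x\in V\}$. Hence, for $V_0\subset V_1\subset\cdots$, the multiplier
$$h=c_0\chi_{V_0}+\sum_{u\ge1}c_u\chi_{V_u\setminus V_{u-1}}$$
defines a martingale transform, and Burkholder's inequality \cite{Bu} gives
\begin{equation}\label{burk}
\wn h\le C\|h\|_\infty .
\end{equation}

\begin{definition}
We say that $h:\Gamma\to\Z$ is a \emph{chain function} if there is a family of subspaces, totally ordered by inclusion, such that $h(x)=h(y)$ whenever $x$ and $y$ belong to the same members of the family.
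\end{definition}

If $\Gamma$ is finite, these are the integer combinations of the characteristic functions of a chain of subspaces. The spectrum of a Walsh polynomial lies in a finite subspace, so \eqref{burk} holds for every chain function.

Let us now recall what happens for the strong-type. The answer is Cohen's idempotent theorem \cite{Co}, whose uniform version is due to Green and Sanders:

\begin{theorem}[\cite{GS}]
If $\Gamma$ is finite and $\|T_{\chi_\Lambda}\|_{L^1\to L^1}\le M$, then $\chi_\Lambda=\sum_{j=1}^L\pm\chi_{V_j}$, where the $V_j$ are subspaces and $L\le C(M)$.
\end{theorem}

The idempotent multipliers of $H^1(\mathbb T)$ have also been classified \cite{Kl}. The sets which give weak-type $(1,1)$ projections on a compact abelian group were studied by Kwapie\'n and Pe\l czy\'nski \cite{KP} under the name of Marcinkiewicz sets. Many particular cases have been decided (see \cite[\S7.5]{EG} for a negative one, and \cite{WXY} for a recent characterization concerning maximal Walsh partial sums). However, to our knowledge, these sets had not been described on any infinite compact group. The proof in \cite{GS} uses that the measures form a Banach algebra, and it is an induction on their norm. Neither tool is available here: weak-type multipliers are not closed under products, and removing one term from a long martingale transform need not lower its norm.

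Our main theorem solves the problem for the Cantor group. The finitely many subspaces of Cohen's theorem are replaced by finitely many chains.

\begin{theorem}\label{main}
For $m:\Gamma\to\Z$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $T_m$ is of weak-type $(1,1)$.
\item $m$ is a finite sum of bounded chain functions.
\item $m$ is bounded, and there is $K$ such that, on every finite subspace of $\Gamma$,
$$m=\sum_{V\in\mathcal P}c_V\chi_V,\qquad c_V\in\Z,\quad|c_V|\le K,$$
for some family $\mathcal P$ of subspaces without $K+1$ pairwise incomparable members.
\end{enumerate}
Moreover, if $\wn m\le M$, the number of functions in {\rm(ii)} and their sup norms are bounded by a constant which depends only on $M$.
\end{theorem}

One consequence is that a scalar endpoint estimate for a projection implies the vector-valued ones:

\begin{corollary}\label{umd}
If $\wn{\chi_\Lambda}<\infty$ and $X$ is a UMD space, then $T_{\chi_\Lambda}$ is bounded on $L^p(G;X)$ for $1<p<\infty$, and from $L^1(G;X)$ to $L^{1,\infty}(G;X)$.
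\end{corollary}

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the parameters in the statement being proved. No constant depends on $\Gamma$.

Section \ref{prelim} contains the notation, three consequences of the weak-type inequality and two lemmas on chains. Theorem \ref{main} is proved in Section \ref{proof}, and Section \ref{appl} is devoted to applications.

\section{Preliminaries and technical lemmas}\label{prelim}

From now until the end of the proof of Proposition \ref{bounded}, $\Gamma$ has finite dimension $n$ and carries the counting measure. We set
$$\Delta_af=f-f(\cdot+a),\qquad E_Vf=\E_{a\in V}f(\cdot+a),\qquad\check f=\sum_xf(x)w_x,$$
where $\E$ denotes an average. A \emph{flag} $\V=(V_u)_{u=0}^n$ is a chain of subspaces with $\dim V_u=u$. For two subspaces, let
$$d(V,W)=\dim(V+W)-\dim W=\dim V-\dim(V\cap W).$$
Then $d(U,W)\le d(U,V)+d(V,W)$, and $d(W,V)\ge d(V,W)$ whenever $\dim W\ge\dim V$.

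Besides the theorems of Ramsey and Dilworth, we shall use the following.

\begin{enumerate}[(A)]
\item (Balog--Szemer\'edi and Ruzsa; see \cite{TV}.) If $a+b+c+d=0$ has at least $\varepsilon|A|^3$ solutions in $A\subseteq\Gamma$, $A\neq\emptyset$, there is a coset $Q$ with $|Q|\le C_\varepsilon|A|$ and $|A\cap Q|\ge|A|/C_\varepsilon$.
\item (\cite{GR}.) Given $r$ and $k$, every $k$-colouring of an $\F$-space of sufficiently large dimension is constant on the nonzero vectors of some $r$-dimensional subspace.
\item (Gallai--Milgram \cite{GM}.) If a finite directed graph has no independent set of $K+1$ vertices, its vertices can be covered by at most $K$ directed paths.
\end{enumerate}

\subsection{Weak-type multipliers}

We have $\|f\|_\infty\le\wn f$, $\|\check f\|_{1,\infty}\le\wn f$ and $\wn{f+g}\le2\wn f+2\wn g$. Also,
$$\wn{f\circ\pi}\le\wn f\qquad\text{for every affine map }\pi:\Gamma'\to\Gamma.$$
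For injective $\pi$, this follows by testing on polynomials with spectrum in the image, and for surjective $\pi$ by Fubini's theorem. Finally, integrating the distribution function,
\begin{equation}\label{low}
\int_{\{|\check f|\le\lambda\}}|\check f|^2\le2\lambda\|\check f\|_{1,\infty},\qquad\text{so that}\qquad\|f\|_2^2\le2\|\check f\|_\infty\|\check f\|_{1,\infty}.
\end{equation}

The first lemma adapts the concentration argument of \cite[Section 5]{GS}.

\begin{lemma}\label{conc}
Given $M$, there is $\delta>0$ such that, for every nonzero $g:\Gamma\to\Z$ with $\wn g\le M$, some coset $x+W$ satisfies:
\begin{enumerate}[\rm(a)]
\item $|E_Wg(x)|\ge\delta$, and $|E_Wg(y)-E_Wg(x)|\ge\delta$ for all $y\notin x+W$;
\item $|W|\ge\delta|\supp g|$ and $|(x+W)\cap\supp g|\ge\delta|W|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=|\supp g|$. By \eqref{low}, $N\le2M\lambda+\lambda^{-2}\int|\check g|^4$. Taking $\lambda=N/(4M)$, we get $\int|\check g|^4\gtrsim N^3$. Since $|g|\le M$, (A) applies to $\supp g$ and gives a coset $Q$. By \eqref{low} for $g|_Q$, some character $\theta$ has $|\sum_Qg\theta|\gtrsim N$. Thus $|\sum_{Q'}g|\gtrsim N$ for a coset $Q'\subseteq Q$ on which $\theta$ is constant.

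Now choose $x+W$, among all cosets, to maximize $|W|\mu^2$, where $\mu=E_Wg(x)$. Comparison with $Q'$ gives $|W|\mu^2\gtrsim N$. Since $|W||\mu|\le MN$ and $|\mu|\le M$, we obtain $|\mu|\gtrsim1$ and (b). If $y\notin x+W$, comparison with the coset $(x+W)\cup(y+W)$ gives $|\mu+E_Wg(y)|\le\sqrt2|\mu|$, and (a) follows.
\end{proof}

\begin{lemma}\label{shatter}
Let $\wn f\le M$, let $x_1,\dots,x_N\in\Gamma$ and let $y:\F^N\to\Gamma$ be affine. If
$$\big|\E_{s\in\F^N}(-1)^{s_j}f(x_j+y(s))\big|\ge\eta,\qquad1\le j\le N,$$
then $N\le4M^2/\eta^2$.
\end{lemma}

\begin{proof}
Apply the multiplier $(r,s)\mapsto f(\sum r_jx_j+y(s))$ to $\varphi(\xi,\theta)=\sum_jw_{e_j}(\xi)\sum_sw_s(\theta)$, for which $\|\varphi\|_1\le\sqrt N$. The result is
$$\sum_jw_{e_j}(\xi)\sum_sf(x_j+y(s))w_s(\theta).$$
At the point $\theta$ where $w_s(\theta)=(-1)^{s_j}$, its modulus is at least $\eta2^N$ for at least half of the $\xi$. There are $N$ such points, and hence $\eta N/2\le M\sqrt N$.
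\end{proof}

The next notion is a relative of the arithmetic connectedness of \cite{GS}.

\begin{definition}
Given $R:\mathbb N^2\to\mathbb N$, we say that $f:\Gamma\to\Z$ is \emph{$R$-regular} if, for all $q$ and $k$, every sequence of $R(q,k)$ points has a subsequence $x_1,\dots,x_k$ such that $f(x_i+x_j+x_l)\bmod q$ is the same for all $i,j,l$, distinct or not.
\end{definition}

Regularity is preserved by composition with linear maps. It is also preserved by sums and differences, with the new function $R(q,R'(q,k))$.

Every chain function is regular with $R(q,k)=qk^2$. Indeed, it is constant on the layers $V_0$, $V_u\setminus V_{u-1}$ of a flag, and we can select $k$ points with the same value modulo $q$ which lie either in one layer or in distinct layers. In both cases, $x_i+x_j+x_l$ lies in the layer of one of the summands.

\begin{lemma}\label{regular}
If $f:\Gamma\to\Z$ and $\wn f\le M$, then $f$ is $R$-regular, with $R$ depending only on $M$.
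\end{lemma}

\begin{proof}
Fix $N=\lfloor16M^2\rfloor+1$ and let $r>N$. By Ramsey's theorem, a long enough sequence has a subsequence $x_1,\dots,x_{2r}$ such that
$$F(t):=f\Big(\sum t_ix_i\Big)=\phi(|t|),\qquad t\in\F^{2r},$$
for some function $\phi$, where the weight $|t|$ is the number of nonzero coordinates. It suffices to see that $\phi(1)=\phi(3)$ if $r$ is large in terms of $M$.

Let $N\le k\le r$. Take $z$ of weight $k+1-N$ whose first $2N$ coordinates vanish, and set
$$y(s)=z+\sum_{j\le N}\big(s_je_j+(1+s_j)e_{N+j}\big).$$
Then $|e_j+y(s)|$ equals $k$ if $s_j=1$, and $k+2$ otherwise. Lemma \ref{shatter} with $\eta=1/2$ forces $\phi(k)=\phi(k+2)$. So $\phi$ is a constant $c$ on the odd integers of $[N,r]$.

Let $g$ be the restriction of $F-c$ to the affine space of vectors of odd weight in $\F^r$. It has multiplier norm at most $4M$ and is supported on vectors of weight less than $N$. If $g\ne0$, then $|\supp g|\ge r$ by symmetry, and Lemma \ref{conc} gives a coset with $2^b\ge\delta r$ elements, at least $\delta2^b$ of which have weight less than $N$. This coset projects injectively onto some $b$ coordinates, so $\delta2^b\le(b+1)^N$. This bounds $b$, and hence $r$. Therefore $g=0$ if $r$ is large.
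\end{proof}

\subsection{Narrow functions}

\begin{definition}
We say that $h$ is \emph{$\kappa$-narrow} along the flag $\V$ if $h=\sum_{u=0}^nh_u$, where $h_u:\Gamma\to\Z$ is $V_u$-invariant, $|h_u|\le\kappa$, and each of the sets
\begin{equation}\label{X}
X_u=V_u+\bigcup_{v\le u}\supp h_v
\end{equation}
consists of at most $\kappa$ cosets of $V_u$. The \emph{levels} of $h$ are the $u$ with $h_u\neq0$.
\end{definition}

Note that $h$ is constant on each coset of $V_u$ outside $X_u$, and that
\begin{equation}\label{l1}
\sum_{v<u}\|h_v\|_1\le\kappa^22^u.
\end{equation}
The sum of a $\kappa$-narrow and a $\kappa'$-narrow function along the same flag is $(\kappa+\kappa')$-narrow.

\begin{lemma}\label{merge}
Let $\V,\mathcal W$ be flags, let $L\in\mathbb N$ and $I=\{u:d(W_u,V_u)\le L\}$. There is a flag $\mathcal U$ such that
$$U_{(u-L)_+}\subseteq W_u\quad\text{for all }u,\qquad U_{(u-L)_+}\subseteq V_u\quad\text{for }u\in I.$$
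If a function is $\kappa$-narrow along $\mathcal W$, or along $\V$ with levels in $I$, it is $2^L\kappa$-narrow along $\mathcal U$.
\end{lemma}

\begin{proof}
Since $n\in I$, we can define $u'=\min\{v\in I:v\ge u\}$. The subspaces $W_u\cap V_{u'}$ increase with $u$ and have dimension at least $u-d(W_{u'},V_{u'})\ge u-L$. Let $\mathcal U$ be any flag containing them. For the last assertion, move $h_u$ to the level $(u-L)_+$, and observe that at each level $u$ of $h$ the set $X_u$ splits into at most $2^L\kappa$ cosets of $U_{(u-L)_+}$.
\end{proof}

\begin{lemma}\label{chains}
A $\kappa$-narrow function $h$ is a sum of at most $C_\kappa$ chain functions, each bounded by $C_\kappa\|h\|_\infty$.
\end{lemma}

\begin{proof}
We argue by induction on the integer $\kappa$, under the following weaker hypothesis: there are subspaces $B_0\subseteq\dots\subseteq B_n$, with $V_u\subseteq B_u$ and $\dim B_u\le u+\kappa$, such that $h$ is constant on each coset of $V_u$ outside $B_u$. (For a narrow function, take the span of $V_u\cup X_u$.) If $\kappa=0$, then $h$ is a chain function.

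Let $\kappa\ge1$. Define $0=u_0<\dots<u_J=n$ by letting $u_{j+1}$ be the least $t>u_j$ with $B_{u_j}\subseteq V_t$, and put $u_{J+1}=n$. Take a basis whose first $u$ vectors span $V_u$ for each $u$, and let $\pi_u$ set the first $u$ coordinates to zero. Then
$$h=h(0)+\sum_{j<J}p_j,\qquad p_j=h\circ\pi_{u_j}-h\circ\pi_{u_{j+1}}.$$
Fix $j$ and write $s=u_j$, $t=u_{j+1}$. The function $p_j$ is $V_s$-invariant, and it vanishes at $0$ and outside $B_t$. For $s\le u<t$, it is constant on the cosets of $V_u$ outside $B_u$.

The space $B_t$ consists of at most $2^{\kappa+1}$ cosets $Q$ of $V_{t-1}$. For each one, choose $y\in Q\cap B_u$ with $u\ge s$ as small as possible, taking $y=0$ if $Q=V_{t-1}$. For $x\in V_{t-1}$ and any $u\geq s$, the condition $y+x\in B_u$ then implies $x\in B_u$. If $t>s+1$, we have $B_s\not\subseteq V_{t-1}$, so $\dim(B_u\cap V_{t-1})\le u+\kappa-1$ for $s\le u<t$. Thus the induction hypothesis applies to $p_j(y+\cdot)$ on $V_{t-1}/V_s$. If $t=s+1$, this space is trivial.

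For $y\notin V_{t-1}$, the identity $\chi_{y+V}=\chi_{V+\F y}-\chi_V$ writes the translate by $y$ of a chain function on $V_{t-1}$ as a difference of two chain functions with the same bound. Consequently, $p_j$ is a sum of $\lesssim1$ chain functions $\phi$, of size $\lesssim\|h\|_\infty$, built from subspaces between $V_{u_j}$ and $B_t\subseteq V_{u_{j+2}}$. Since $p_j(0)=0$, we may replace each $\phi$ by $\phi-\phi(0)\chi_{V_{u_j}}$, which is supported in $V_{u_{j+2}}\setminus V_{u_j}$. Adding the $k$-th summands over all even $j$, or over all odd $j$, now gives a chain function with the same bound.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first find boundedly many flags which control the multiplier. Next we split it into narrow functions, which may be large. Finally we rearrange these so that they become bounded.

\begin{proposition}\label{flags}
Let $f:\Gamma\to\Z$ satisfy $\wn f\le M$, with $M\ge1$, and let $K=\lfloor16M\rfloor$. There are flags $\V^1,\dots,\V^K$ and $A=A(M)$ such that, for $0\le u\le n$,
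\begin{equation}\label{size}
\|\Delta_{a_1}\cdots\Delta_{a_K}f\|_2^2\le A2^u,\qquad\forall a_1\in V^1_u,\dots,a_K\in V^K_u.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the set of nonzero functions $g=\Delta_{a_1}\cdots\Delta_{a_K}f$, with $a_i\in\Gamma$ arbitrary. Since $\wn g\le4^KM$, Lemma \ref{conc} assigns to each of them a coset $x_g+W_g$, with a common $\delta=\delta(M)$.

\medskip\noindent
\emph{Step 1. There is $L=L(M)\in\mathbb N$ such that, among any $N=K+1$ members of $\mathcal G$, some two satisfy $d(W_g,W_{g'})\le L$.}

Suppose that $g_1,\dots,g_N$, with cosets $x_j+W_j$, have $d(W_k,W_j)>L$ for all $k\ne j$. Put $B=2^{N+N^2}M$, fix $r$ with $2^r\ge2NB$, and let $b$ be large in terms of $M$.

Choose, independently and uniformly, points $y_j\in x_j+W_j$ and linear maps $\pi_j:\F^b\to W_j$. By Lemma \ref{conc}(b) and $b$ applications of the Cauchy--Schwarz inequality, as in Szemer\'edi's cube lemma, with probability at least $\delta^{N2^b}$ we have $y_j+\pi_j(\F^b)\subseteq\supp g_j$ for all $j$. On the other hand, if $t_k\ne0$ for some $k\ne j$, then $y_j+\sum_i\pi_it_i$ is uniformly distributed on a coset of a subspace containing $W_j+W_k$. So it lies in $\supp g_j$ with probability at most $2^{-L}/\delta$. Hence, if $L$ is large in terms of $b$ and $M$, there is a choice for which
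\begin{equation}\label{isolate}
g_j\Big(y_j+\sum_i\pi_it_i\Big)\ne0\iff t_k=0\ \text{ for all }k\ne j.
\end{equation}

Let $T_0$ be spanned by the $y_j$ and the $NK$ vectors which define the $g_j$, so that $\dim T_0\le N^2$. Set
$$F(t_0,t_1,\dots,t_N)=f\Big(t_0+\sum_i\pi_it_i\Big),\qquad t_0\in T_0.$$
There are $r$-dimensional subspaces $T_j\subseteq\F^b$ such that, on $T_0\times\dots\times T_N$, $F$ depends only on $t_0$ and on which $t_j$ vanish. To see this, first restrict $t_j$ to a subspace of dimension $b_j$, where $b_1<\dots<b_N=b$ increase fast enough. Then apply (B) for $j=N,\dots,1$, colouring $t_j$ by the function which $F$ induces on the other variables. At that moment, the number of colours is bounded in terms of $M$, $r$ and $b_1,\dots,b_{j-1}$.

On this product we therefore have a unique expansion
$$F=\sum_{S\subseteq\{1,\dots,N\}}\phi_S(t_0)\prod_{k\notin S}\chi_{\{t_k=0\}},$$
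with $\phi_S:T_0\to\Z$ and $\|\phi_S\|_1\le B$. Apply, in the variable $t_0$, the differences which define $g_j$, and evaluate at $y_j$. By \eqref{isolate}, the coefficient corresponding to $S=\{j\}$ is not zero. Thus $\phi_j:=\phi_{\{j\}}\ne0$.

Since $\|\check\phi_j\|_\infty\le\|\phi_j\|_1\le\|\phi_j\|_2^2$, \eqref{low} gives $\|\check\phi_j\|_{1,\infty}\ge1/2$. As $\check\phi_j$ takes integer values, there is an integer $k_j\ge0$ with
$$2^{k_j}\le B,\qquad\big|\{|\check\phi_j|\ge2^{k_j}\}\big|\ge2^{-k_j-2}.$$
Shrink $T_j$ so that $|T_j|=2^{r-k_j}\ge2N$. Consider the characters $(\theta_0,\dots,\theta_N)$ for which $\theta_j$ is the only trivial one among $\theta_1,\dots,\theta_N$. There,
$$\check F=|T_j|\check\phi_j(\theta_0)+\check\phi_\emptyset(\theta_0).$$
So $|\check F|\ge2^{r-1}$ on a set of such characters of measure at least $2^{-k_j-2}/(2|T_j|)=2^{-r-3}$. These $N$ sets are disjoint, and hence $N/16\le\|\check F\|_{1,\infty}\le M$, contrary to the choice of $K$.

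\medskip\noindent
\emph{Step 2. Any intersection of spaces $W_g$ equals the intersection of $\lesssim1$ of them.}

This is the argument of Baldwin and Saxl \cite{BS}. If no term of $W_1\cap\dots\cap W_N$ can be omitted, where now $N$ is arbitrary and $W_j=W_{g_j}$, take $v_j\in\bigcap_{k\ne j}W_k\setminus W_j$ and $y(s)=\sum s_kv_k$. By Lemma \ref{conc}(a),
$$\big|\E_s(-1)^{s_j}E_{W_j}g_j(x_{g_j}+y(s))\big|\ge\delta/2.$$
Now, $E_{W_j}g_j$ is a combination of translates of $f$ whose coefficients have absolute sum at most $2^K$. So Lemma \ref{shatter} applies to $f$ with $\eta=2^{-K-1}\delta$, and $N\lesssim1$.

\medskip\noindent
\emph{Step 3. Construction of the flags.}

Order $\mathcal G$ linearly so that $\dim W_g$ is nondecreasing. Draw an arc from $g$ to $g'>g$ if $d(W_g,W_{g'})\le L$. By Step 1, independent sets have at most $K$ vertices, and by (C), $K$ paths cover $\mathcal G$.

Let $W_1,W_2,\dots$ be the spaces along one path. Fix $i$ and put $\rho(j)=d(W_i,W_j)$ for $j\ge i$, so that $\rho(i)=0$ and $\rho(j+1)\le\rho(j)+L$. We claim that $\rho<2LK$. Otherwise, for $0\le k\le K$, let $j_k$ be the first index with $\rho(j_k)\ge2Lk$. Then $\rho(j_k)<2Lk+L$, and
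$$d(W_{j_k},W_{j_l})\ge\rho(j_l)-\rho(j_k)>L,\qquad k<l,$$
which gives an independent set of $K+1$ vertices.

By the claim and Step 2, $\bigcap_{j\ge i}W_j$ has codimension at most $C=C(M)$ in $W_i$. These intersections increase with $i$, so they belong to a flag. We obtain $K$ flags such that every $W_g$ contains a member of one of them with codimension at most $C$.

Finally, let $g\ne0$ be the function in \eqref{size}. If $\dim W_g\ge u+C$, then $a_i\in W_g$ for some $i$. Since $g(\cdot+a_i)=-g$, this would give $E_{W_g}g=0$, contradicting Lemma \ref{conc}(a). Hence $\|g\|_2^2\lesssim|\supp g|\lesssim|W_g|\lesssim2^u$.
\end{proof}

\begin{proposition}\label{narrow}
Let $K\ge1$, and let $f:\Gamma\to\Z$ be $R$-regular and satisfy \eqref{size} for some flags $\V^1,\dots,\V^K$. Then $f$ is a constant plus $K$ functions, each $\kappa$-narrow along some flag, where $\kappa=\kappa(K,A,R)$.
\end{proposition}

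\begin{proof}
We use induction on $K$. Let $P_u=\prod_i(I-E_{V^i_u})$. Averaging the differences in \eqref{size} gives $\|P_uf\|_2^2\le A2^u$. Moreover, $P_0=0$, $f-P_nf$ is constant, and
$$P_{u+1}-P_u=\sum_{i=1}^K(E_{V^i_u}-E_{V^i_{u+1}})\prod_{j<i}(I-E_{V^j_u})\prod_{j>i}(I-E_{V^j_{u+1}}),$$
where each term is an orthogonal projection dominated by $P_{u+1}$. Therefore
$$f=\text{constant}+\sum_{i=1}^K\sum_{u<n}f_{i,u},\qquad\|f_{i,u}\|_2^2\lesssim2^u,$$
with $f_{i,u}$ real and $V^i_u$-invariant. Write $f_i^{<u}=\sum_{v<u}f_{i,v}$, so that $\|f_i^{<u}\|_2^2\lesssim2^u$. Let $\V=\V^1$ and $g=f_1^{<n}$.

Let $\ell$ be a large integer, to be fixed in terms of $K,A,R$. The implicit constants below do not depend on it. We call $u<n$ \emph{far} if $d(V^i_u,V_u)>2\ell$ for all $i\ge2$.

\medskip\noindent
\emph{Step 1. Rounding $g$.}

For a coset $Q$ of a member of $\V$, define
$$\omega(Q)=\E_{x,x'\in Q}|g(x)-g(x')|,\qquad\tilde\omega(Q)=\E_{x,x'\in Q}\operatorname{dist}(g(x)-g(x'),\Z).$$
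Since $g-f_1^{<u}$ is $V_u$-invariant,
\begin{equation}\label{few}
\sum_{Q\in\Gamma/V_u}\omega(Q)^2\le\sum_{Q\in\Gamma/V_u}\E_{x,x'\in Q}|g(x)-g(x')|^2\lesssim1.
\end{equation}
For $z=(x,x',a_2,\dots,a_K)\in\Gamma^{K+1}$, put $D=\Delta_{a_2}\cdots\Delta_{a_K}$ and
$$\Psi(z)=Df(x)-Df(x')\in\Z.$$
If $u$ is far and $Q\in\Gamma/V_{u+1}$, a \emph{sample of $Q$} will be a uniformly distributed $z\in Q\times Q\times\prod_{i\ge2}V^i_{u-\ell}$. We claim that
\begin{equation}\label{sample}
\E\big|\Psi(z)-(g(x)-g(x'))\big|^2\lesssim2^{-\ell}.
\end{equation}
Indeed, write $a_S=\sum_{i\in S}a_i$. The difference is a signed sum of the terms
$$f_1^{<u+1}(x+a_S)\quad(\emptyset\ne S\subseteq\{2,\dots,K\}),\qquad Df_i^{<u-\ell}(x)\quad(i\ge2),$$
and of the same terms with $x'$. As $u$ is far, $x+a_S$ is uniformly distributed on a coset of dimension at least $u+\ell$, which controls the terms of the first kind. For the second kind, use $\|Df_i^{<u-\ell}\|_2^2\lesssim2^{u-\ell}$ and $|Q|=2^{u+1}$. This proves \eqref{sample}, and in particular $\tilde\omega(Q)\lesssim2^{-\ell/2}$.

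By Markov's inequality, every coset $Q$ of a member of $\V$ contains a point $x_Q$ with
$$\E_{x\in Q}|g(x)-g(x_Q)|\le3\omega(Q),\qquad\E_{x\in Q}\operatorname{dist}(g(x)-g(x_Q),\Z)\le3\tilde\omega(Q).$$
Let $\mu_u=g(x_Q)$ on each $Q\in\Gamma/V_u$, so that $\mu_0=g$ and $\mu_n$ is constant. Write
$$\mu_u-\mu_{u+1}=h_u+\varepsilon_u,$$
where $h_u$ is obtained by rounding to a nearest integer. If $Q'\in\Gamma/V_u$ is a half of $Q\in\Gamma/V_{u+1}$, then $\omega(Q')\le4\omega(Q)$, and the same holds for $\tilde\omega$. Averaging the triangle inequality over $Q'$, we get
$$|\mu_u-\mu_{u+1}|\le18\omega(Q),\qquad|\varepsilon_u|\le18\tilde\omega(Q)\qquad\text{on }Q.$$
Hence $|h_u|\lesssim1$, and
\begin{equation}\label{errors}
\|\varepsilon_u\|_2\le\|\mu_u-\mu_{u+1}\|_2\lesssim2^{u/2},\qquad\|\varepsilon_u\|_\infty\lesssim2^{-\ell/2}\ \text{ if $u$ is far}.
\end{equation}

\medskip\noindent
\emph{Step 2. For large $\ell$, the function $h=\sum_{u\text{ far}}h_u$ is narrow along $\V$, with constant $\lesssim1$.}

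If $h_u$ is not identically zero on $Q\in\Gamma/V_{u+1}$, then $\omega(Q)\ge1/36$. So it suffices to bound $N$ in the following situation: $u_1\le\dots\le u_N\le t<n$, the $u_j$ are far, and the cosets $Q_j\in\Gamma/V_{u_j+1}$ have $\omega(Q_j)\ge1/36$ and lie in distinct cosets of $V_{t+1}$.

Take independent samples $z_j$ of $Q_j$. For large $\ell$, \eqref{few} and \eqref{sample} give $\E|\Psi(z_j)|\ge1/72$ and $\E\Psi(z_j)^2\lesssim1$. By the inequalities of Cauchy--Schwarz and Chebyshev, there are $q\in\mathbb N$ and $c>0$, independent of $\ell$, such that
$$\mathbb P\big(0<|\Psi(z_j)|<q\big)\ge c.$$
The function $\Psi$ is regular. So there is $N_0\lesssim1$ such that, among any $N_0$ points where $\Psi\not\equiv0\pmod q$, there are three at whose sum $\Psi$ does not vanish.

Let $N_1=\lceil2N_0/c\rceil$. In any set of $N_1$ indices, with probability at least $c/2$, at least $N_0$ satisfy $0<|\Psi(z_j)|<q$. Therefore that set contains a triple $i<j<k$ with
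\begin{equation}\label{rich}
\mathbb P\big(\Psi(z_i+z_j+z_k)\ne0\big)\ge c':=c/(2N_1^3).
\end{equation}
If $N\ge N_1$, double counting shows that $\gtrsim N^3$ triples satisfy \eqref{rich}.

On the other hand, $z_i+z_j+z_k$ is a sample of the coset $Q_i+Q_j+Q_k$ of $V_{u_k+1}$. For large $\ell$, \eqref{rich} and \eqref{sample} imply $\omega(Q_i+Q_j+Q_k)\ge c'/2$. For fixed $j$ and $k$ these cosets are distinct, so by \eqref{few} only $\lesssim1$ values of $i$ can occur. Thus $N^3\lesssim N^2$, as required.

\medskip\noindent
\emph{Step 3. The remainder.}

If $K=1$, every $u<n$ is far and $\tilde\omega=0$, so $f-h$ is constant and we are done. Let $K\ge2$. For $i\ge2$, let $\mathcal U^i$ be the flag given by Lemma \ref{merge} for $\V$, $\V^i$ and $L=2\ell$. Take $a_i\in U^i_s$. Then $D$ annihilates $f_{i,u}$ for $i\ge2$ and $u\ge s+2\ell$. It also annihilates $\mu_u-\mu_{u+1}$ if $u\ge s+2\ell$ is not far. Hence
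$$F:=D(f-h)=\sum_{u\text{ far}}D\varepsilon_u+F_1,\qquad\|F_1\|_2\lesssim2^{\ell+s/2}.$$
Suppose that $H=\|F\|_2^2>0$. Since $F$ takes integer values, $\|F\|_1\le H$. Let $t=\min(n,\lceil\log_22H\rceil)$ and $F'=F-E_{V_t}F$. We have $\|E_{V_t}F\|_2^2\le2^{-t}H^2\le H/2$ if $t<n$, and $E_{V_t}F=0$ if $t=n$. Moreover, $\|F'\|_1\le2H$, $\|F'\|_2\le H^{1/2}$, and $F'$ is orthogonal to $D\varepsilon_u$ for $u\ge t$. By \eqref{errors},
\begin{align*}
\frac H2\le\langle F',F\rangle&\lesssim\sum_{u<t}\min\big(2^{-\ell/2}H,\,2^{u/2}H^{1/2}\big)+2^{\ell+s/2}H^{1/2}\\
&\lesssim2^{-\ell/4}H+2^{\ell+s/2}H^{1/2},
\end{align*}
where we have bounded the minimum by the geometric mean and used $2^t\le4H$.

Fixing $\ell$ large enough, we obtain $H\lesssim4^\ell2^s$. So $f-h$ satisfies \eqref{size} for the $K-1$ flags $\mathcal U^i$, with a new constant. By Lemma \ref{chains}, $h$ is a sum of $\lesssim1$ chain functions, and therefore $f-h$ is $R'$-regular, with $R'$ depending only on $K,A,R$. The induction hypothesis finishes the proof.
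\end{proof}

\begin{proposition}\label{bounded}
Let $f=h^1+\dots+h^K$, where $h^i$ is $\kappa$-narrow along $\V^i$, and assume that $|f|\le M$. Then $f$ is a sum of at most $C$ chain functions bounded by $C$, where $C=C(K,\kappa,M)$.
\end{proposition}

\begin{proof}
The case $K=1$ is Lemma \ref{chains}, and we argue by induction. Write $\V=\V^1$ and $h=h^1=\sum h_u$, with $X_u$ as in \eqref{X}. Fix $L$ with $2^L\ge K2^{K+1}\kappa$. We say that a pair $s<t$ is \emph{linked} if some member $W$ of some $\V^i$, $i\ge2$, satisfies
\begin{equation}\label{link}
d(V_s,W)\le L,\qquad d(W,V_t)\le L.
\end{equation}
Every pair $s<n$ is linked, by $W=\Gamma$. Define $0=u_0<\dots<u_J=n$ by letting $u_{j+1}$ be the least $t>u_j$ linked with $u_j$, and put
$$p_j=\sum_{u_j\le u<u_{j+1}}h_u,\qquad0\le j<J.$$

\medskip\noindent
\emph{Step 1. $|p_j|\lesssim1$.}

Since a single $h_u$ is bounded, it suffices to bound $p=\sum_{s\le u<t}h_u$ when the pair $s<t$ is not linked. In this case $d(\Gamma,V_t)>L$. For $i\ge2$, let $W^i$ be the smallest member of $\V^i$ with $d(W^i,V_t)>L$. Its predecessor does not satisfy \eqref{link}, and hence $d(V_s,W^i)\ge L$. Let $X^i$ be the set \eqref{X} for $h^i$ at the level $\dim W^i$.

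Take two cosets $Q,Q'$ of $V_s$ in the same coset of $V_t$. Choose $x\in Q$, $x'\in Q'$ and $a_i\in W^i$ independently and uniformly, and define $D$ and $a_S$ as before. Each of the events
$$x+a_S\in X^i,\qquad x'+a_S\in X^i,\qquad x+a_S\in X_t\ \ (\text{here }S\ne\emptyset)$$
has probability at most $2^{-L}\kappa$. So, with probability at least $1/2$, none of them occurs. Then $Dh^i(x)=Dh^i(x')=0$ for $i\ge2$, and $h(x+a_S)=h(x'+a_S)$ for $S\neq\emptyset$. Consequently,
$$|h(x)-h(x')|=|Df(x)-Df(x')|\le2^KM.$$
By \eqref{l1}, with probability at least $3/4$, $|\sum_{u<s}h_u|\le8\kappa^2$ at both $x$ and $x'$. Therefore the constant values of $p$ on $Q$ and $Q'$ differ by at most $2^KM+16\kappa^2$. Again by \eqref{l1}, the mean of $|p|$ on a coset of $V_t$ is at most $\kappa^2$. Thus $|p|\le2^KM+17\kappa^2$.

\medskip\noindent
\emph{Step 2. Moving the unbounded part of $h$ to the other flags.}

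Let $W\in\V^{i(j)}$ link $u_j$ with $u_{j+1}$, and set $Z_j=V_{u_j}+(W\cap V_{u_{j+1}})$. Then $d(Z_j,W)\le L$ and $d(W,Z_j)\le L$, so that
\begin{equation}\label{close}
V_{u_j}\subseteq Z_j\subseteq V_{u_{j+1}},\qquad d\big(V^{i(j)}_{\dim Z_j},Z_j\big)\le2L.
\end{equation}
Let $\mathcal Z$ be a flag containing all the $V_{u_j}$ and $Z_j$. Put $Y_0=\emptyset$ and, for $j\ge1$, $Y_j=X_{u_{j-1}}+Z_{j-1}$. This set consists of at most $\kappa$ cosets of $Z_{j-1}$, and $X_{u_{j-1}}\subseteq Y_j\subseteq X_{u_j}$. Define
$$q'=\sum_{j<J}p_j\chi_{X_{u_j}},\qquad q=\sum_{j<J}p_j\chi_{Y_j}.$$
By Step 1, $q'$ is narrow along both $\V$ and $\mathcal Z$, with its $j$-th term at the level $u_j$. Likewise $q$ is narrow along $\mathcal Z$, with its $j$-th term at the level $\dim Z_{j-1}$; at most two terms share a level. All these narrowness constants are $\lesssim1$. Moreover,
$$h-q'=h_n+\sum_jp_j\chi_{X_{u_{j+1}}\setminus X_{u_j}},\qquad q'-q=\sum_jp_j\chi_{X_{u_j}\setminus Y_j}$$
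are bounded, because the sets in each sum are disjoint. So Lemma \ref{chains} gives the desired decomposition of $h-q$.

Finally, split $q=\sum_{i\ge2}q^i$, where $q^i$ collects the terms with $i(j-1)=i$. By \eqref{close} and Lemma \ref{merge}, $h^i+q^i$ is narrow along some flag, with constant $\lesssim1$. The induction hypothesis now applies to the bounded function
$$f-(h-q)=\sum_{i\ge2}(h^i+q^i),$$
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{burk}, (ii) implies (i), and clearly (ii) implies (iii).

Assume first that $\Gamma$ is finite and $\wn m\le M$. By Proposition \ref{flags}, Lemma \ref{regular} and Proposition \ref{narrow}, $m$ is an integer constant plus $K$ functions which are $\kappa$-narrow, where $K$ and $\kappa$ depend only on $M$. Taking means and using \eqref{l1}, we see that the constant is bounded, so it can be absorbed in one of them. Proposition \ref{bounded} then gives (ii) with the stated uniformity.

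If $\Gamma$ is finite and (iii) holds, Dilworth's theorem splits $\mathcal P$ into $K$ chains. Each chain contributes a $K$-narrow function, and Proposition \ref{bounded} gives (ii) with bounds depending only on $K$ and $\|m\|_\infty$.

Now let $\Gamma$ be arbitrary, and assume (i) or (iii). There is $C$ such that, on every finite subspace $F$, we have $m=\sum_{i\le C}h_i^F$, where $|h_i^F|\le C$ and the integer-valued function $h_i^F$ is constant on the layers of a flag of $F$. Let $v_i^F(x)$ be the index of the layer containing $x$. Take an ultrafilter on the set of finite subspaces which contains all the sets $\{F:F\supseteq F_0\}$. Let $h_i=\lim_Fh_i^F$, and write $x\preceq_iy$ if $v_i^F(x)\le v_i^F(y)$ along the ultrafilter.

This is a total preorder, and the sets $\{x:x\preceq_iy\}$ form a chain of subspaces. If $x$ and $y$ belong to the same members of this chain, then $x\preceq_iy\preceq_ix$, so $h_i(x)=h_i(y)$. Thus the $h_i$ are bounded chain functions, and $m=\sum_ih_i$.
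\end{proof}

\section{Applications and examples}\label{appl}

\subsection{Vector-valued extensions}

\begin{proof}[Proof of Corollary \ref{umd}]
In a UMD space, martingale transforms by bounded real sequences satisfy both estimates \cite{Bu2}. By Theorem \ref{main}, on polynomials with spectrum in any finite subspace, $T_{\chi_\Lambda}$ is a sum of boundedly many such transforms, with uniformly bounded coefficients. The result follows by density.
\end{proof}

\subsection{A testing criterion}

\begin{corollary}\label{test}
Let $m:\Gamma\to\Z$. Then $T_m$ is of weak-type $(1,1)$ if and only if it is bounded on $L^p$ for some $1<p<2$ and
\begin{equation}\label{kernel}
\sup_Q\Big\|\sum_{x\in Q}m(x)w_x\Big\|_{1,\infty}<\infty,
\end{equation}
where $Q$ runs over the cosets of finite subspaces.
\end{corollary}

\begin{proof}
The necessity follows by interpolation with $L^2$ and by testing on $\sum_{x\in Q}w_x$.

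Conversely, the supremum in \eqref{kernel} dominates $\|m\|_\infty$, does not increase under affine substitutions, and satisfies the same quasi-triangle inequality as $\wn\cdot$. So it can replace $\wn\cdot$ everywhere in the proof that (i) implies (ii), except in Lemma \ref{shatter}. That lemma is applied only to affine substitutions of $m$, which do not increase the $L^p$ multiplier norm either. Its test function gives
$$\eta(N/2)^{1/p}\le\|T_m\|_{L^p\to L^p}\sqrt N,$$
which again bounds $N$. In Lemma \ref{regular}, we take $N$ larger than the resulting bound for $\eta=1/2$. Hence $m$ satisfies (ii).
\end{proof}

Neither condition in Corollary \ref{test} can be omitted. The Rademacher projection of the introduction satisfies only the first one. For the other direction, let $\Gamma$ have a basis $e_1,e_2,\dots$, and let $v(x)$ be the position of the last nonzero coordinate of $x$. Consider
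$$\Lambda=\{(x,y)\in\Gamma\times\Gamma:x\ne0,\ y_{v(x)}=1\}.$$
Its intersection with a finite coset is a disjoint union of cosets, with at most three of each size, and this implies \eqref{kernel}. But $\chi_\Lambda(e_j,s)=s_j$, so the proof of Lemma \ref{shatter} shows that $T_{\chi_\Lambda}$ is unbounded on $L^p$ for every $p<2$.

\begin{remark}
Our bounds come from Ramsey theorems, and we make no claim about their optimal order. Also, Theorem \ref{main} concerns only groups of exponent $2$. On the circle there are further examples, such as the Riesz projection, and the present argument does not give a classification there.
\end{remark}

\end{document}
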